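\documentclass[a4paper,10pt,reqno]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\di}{\,\mathrm{d}}
\newcommand{\jp}{\langle p\rangle}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\TT}{\mathcal{T}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}

\title{Lagrangian structure of weak solutions\\ to the relativistic Vlasov--Maxwell system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every bounded finite energy weak solution of the three-dimensional relativistic Vlasov--Maxwell system is transported by a unique measure preserving flow. In particular it is renormalized and conserves all its Casimir integrals, although the electromagnetic field is only square integrable.

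The proof corrects the distance between two trajectories by means of the Green function of a Lorentz contracted Laplacian. It also gives a Lusin-type regularity result for the flow, strong compactness of solutions, and global renormalized solutions for all finite energy data with merely integrable density.
\end{abstract}

\tableofcontents

\section*{Introduction}

A collisionless plasma of relativistic particles is described by a density $f(t,x,p)\ge0$, with $x,p\in\R^3$, and by an electromagnetic field $F=(E,B)$. Setting $\jp:=\sqrt{1+|p|^2}$ and $v=v(p):=p/\jp$, the equations are
\begin{gather}
\partial_tf+v\cdot\nabla_xf+(E+v\times B)\cdot\nabla_pf=0,\tag{V}\label{V}\\
\partial_tE=\curl B-j,\qquad \partial_tB=-\curl E,\qquad \dive E=\rho,\qquad\dive B=0,\tag{M}\label{M}\\
\rho=\int f\di p,\qquad j=\int vf\di p.\tag{S}\label{S}
\end{gather}
Global weak solutions of arbitrary size have been available since the work of DiPerna and Lions \cite{DLvm}; see also \cite{Rein}. A smooth solution is constant along the trajectories of the Lorentz force, and so it conserves all the Casimir integrals $\int\beta(f)$. For a weak solution the energy bound only gives $F\in L^\infty_tL^2_x$. To our knowledge it has remained open whether the trajectories are then well defined, whether $f$ follows them, and even whether $\|f(t)\|_{L^2}$ is constant.

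\medskip

Questions of this kind belong to the theory of flows of rough vector fields. This was founded in \cite{DLode} for Sobolev fields, extended to $BV$ fields in \cite{Amb} and made quantitative by Crippa and De Lellis \cite{CDL}; see \cite{BCDJ,DF} for recent developments. For the Vlasov--Poisson system the field has one more derivative than the charge, and the Lagrangian structure of solutions was established in \cite{ACF,BBCvp}.

Maxwell's equations give no such gain, and the known results are partial. Champagnat and Jabin \cite{CJ} constructed the flow of Newton's equations for bounded forces in $H^{3/4}$. The closest result to ours is due to Jabin and Masmoudi \cite{JM}, who treated finite energy solutions of Maxwell's equations in vacuum, that is with $\rho=j=0$. For the coupled system, Bardos, Besse and Nguyen \cite{BBN} proved renormalization assuming fractional Sobolev regularity of the solution. Borrin \cite{Bor} obtained the Lagrangian structure assuming integrability of derivatives of $j$ up to the second order. The lack of a renormalization theorem is also a well known obstruction in the theory of collisional plasmas \cite{Lions,ASR}.

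\medskip

Our main result is Theorem~\ref{thm:main}. It provides the flow and the Lagrangian structure for any finite energy solution of \eqref{M} whose sources are finite measures. It therefore applies to every bounded finite energy weak solution of \eqref{V}--\eqref{S}, with no additional hypothesis (Theorem~\ref{thm:rvm}). Slightly more integrable sources give a Lusin--Lipschitz estimate for the flow (Theorem~\ref{thm:lusin}) and the local renormalization property with an $L^1$ right hand side (Theorem~\ref{thm:source}). Finally we obtain global solutions when the initial density is only integrable (Theorem~\ref{thm:existence}).

Our use of a Green function has a precedent in the paper \cite{BS} of Bru\`e and Semola on flows in $\mathrm{RCD}$ spaces. There the derivative of the distance between two trajectories cannot be estimated, and the distance is replaced by an expression involving the Green function. The equation solved by the Green function turns point values of the vector field into integrals. An integration by parts then leaves only those derivatives of the field which are under control. In \cite{BS} these are the symmetric derivative and the divergence. Here they are the combinations appearing in \eqref{M}, and the appropriate Green function is the Coulomb potential of a charge moving with the particle.

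Several other ingredients have precedents. That particles slower than light do not resonate with waves is the principle behind \cite{GS,BGP}, and it is exploited along trajectories in \cite{JM}. Dressing a charge with its co-moving field is classical in electrodynamics \cite{Spohn}. To handle measure sources we use a logarithmic loss as in \cite{Jabin}, and different weights for positions and momenta as in \cite{BBC,Iac}.

We do not prove uniqueness for the nonlinear system, nor conservation of energy. The bound $|v|<1$ is essential, so the non relativistic system is not covered.

\medskip

Section~\ref{sec:prel} fixes the notions of solution and of flow, and records the results we take from the literature. Section~\ref{sec:core}, the heart of the paper, treats \eqref{V} with a prescribed field. Section~\ref{sec:nonlinear} contains the consequences for the coupled system.

\section{Preliminaries}\label{sec:prel}

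\subsection{Fields and solutions}

We fix $T>0$ and write $z=(x,p)\in\R^6$. The map $v$ is $1$-Lipschitz and the matrix $\nabla v$ is symmetric. Given $F=(E,B)$ we set
\[
K(t,x,p):=E(t,x)+v(p)\times B(t,x),\qquad b:=(v,K).
\]
Then $|K|\le2|F|$, the vector field $b$ is divergence free on $\R^6$, and \eqref{V} reads $\partial_tf+\dive(bf)=0$.

\begin{definition}
A \emph{Maxwell field} is a distributional solution $F\in L^\infty((0,T);L^2(\R^3))$ of \eqref{M} whose sources $J=(\rho,j)$ form a bounded, weakly$^*$ measurable family of finite measures on $\R^3$.
\end{definition}

We always take the representative of $F$ which is weakly continuous on $[0,T]$. A superscript $\eps$ denotes convolution in $x$ with a standard mollifier. Thus $F^\eps$ is a Maxwell field with sources $J^\eps$, and $F^\eps\to F$ in $L^2((0,T)\times\R^3)$. By \eqref{M}, $F^\eps$ and all its spatial derivatives are bounded and Lipschitz in time. Hence $b^\eps$ has a classical flow $Z^\eps_t=(X^\eps_t,P^\eps_t)$, which preserves the Lebesgue measure.

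\begin{definition}
Let $f\ge0$ have finite kinetic energy, that is $\jp f\in L^\infty((0,T);L^1(\R^6))$. We call $f$ a \emph{bounded solution} if it is bounded and solves \eqref{V} in distributions on $(0,T)\times\R^6$. We call it a \emph{renormalized solution} if $\beta(f)$ solves \eqref{V} for every bounded Lipschitz function $\beta$.
\end{definition}

A bounded solution has a weakly$^*$ continuous representative $[0,T]\ni t\mapsto f_t$, which we use. The truncations $f\wedge k$ of a renormalized solution are bounded solutions.

Splitting the integrals at $|p|=R$ and optimizing in $R$ gives the standard bounds
\begin{equation}\label{eq:interp}
\int f\di p\le C\|f\|_\infty^{1/4}\Big(\int\jp f\di p\Big)^{3/4},\qquad
\int\frac{f}{\jp}\di p\le C\|f\|_\infty^{1/2}\Big(\int\jp f\di p\Big)^{1/2}.
\end{equation}

The next two results are needed only in Section~\ref{sec:nonlinear}. Both are found in \cite{DLvm,Rein}. The energy is $\mathcal E(f,F):=\int\jp f\di z+\frac12\int|F|^2\di x$.

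\begin{theorem}[Weak solutions]\label{thm:DL}
Let $0\le f_0\in L^\infty(\R^6)$ and $F_0=(E_0,B_0)$ have finite energy, with $\dive E_0=\int f_0\di p$ and $\dive B_0=0$. Then \eqref{V}--\eqref{S} has a global distributional solution with these data such that $f\ge0$ is bounded and $\mathcal E(f_t,F_t)\le\mathcal E(f_0,F_0)$.
\end{theorem}

\begin{theorem}[Velocity averaging]\label{thm:av}
Let $u_n$ and $w_n$ be bounded in $L^2_{\rm loc}((0,T)\times\R^6)$, with $\partial_tu_n+v\cdot\nabla_xu_n=\dive_pw_n$. For every $\psi\in C_c^\infty(\R^3)$ the sequence $\int u_n\psi(p)\di p$ is relatively compact in $L^2_{\rm loc}((0,T)\times\R^3)$.
\end{theorem}

\subsection{Regular Lagrangian flows}

An \emph{integral curve} is an absolutely continuous $\gamma:[0,T]\to\R^6$ with $\dot\gamma=b(t,\gamma)$ a.e. We write $\mathrm{ev}_t(\gamma):=\gamma(t)$.

\begin{definition}
A \emph{regular Lagrangian flow} on a Borel set $O\subset\R^6$ is a Borel map $Z:O\to C([0,T];\R^6)$ such that:
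\begin{itemize}
\item[1)] for a.e.\ $z\in O$ the curve $t\mapsto Z_t(z)$ is an integral curve starting at $z$;
\item[2)] $(Z_t)_\#(1_O\di z)\le C\di z$ for some constant $C$ and all $t$.
\end{itemize}
\end{definition}

The link with \eqref{V} is Ambrosio's superposition principle \cite{AC}. It states that a nonnegative solution $f$ of $\partial_tf+\dive(bf)=0$ with bounded mass and with $\iint\frac{|b|}{1+|z|}f\di z\di t<\infty$ satisfies
\begin{equation}\label{eq:super}
f_t\di z=(\mathrm{ev}_t)_\#\eta\qquad\text{for all }t\in[0,T],
\end{equation}
for some finite measure $\eta$ concentrated on integral curves. Every bounded solution meets these assumptions. Indeed $|b|/(1+|z|)\le1+2|F|/\jp$, and $\int\jp^{-1}f\di p\in L^\infty_tL^2_x$ by \eqref{eq:interp}.

\section{Flows generated by Maxwell fields}\label{sec:core}

We begin with the Sobolev case, which is our model. If $M$ denotes the Hardy--Littlewood maximal operator, then every $u\in C^1$ satisfies
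\begin{equation}\label{eq:haj}
|u(x)-u(x')|\le C|x-x'|\big(M|\nabla u|(x)+M|\nabla u|(x')\big).
\end{equation}
Applied to the vector field, this bounds the logarithmic derivative of the distance between two trajectories by an integrable function. The estimates of \cite{CDL} rest on this fact. For the Lorentz force the derivative of $|P_1-P_2|$ contains $F(t,X_1)-F(t,X_2)$. No bound like \eqref{eq:haj} can hold for it, since free waves are as rough as their initial data. Nevertheless we prove the following.

\begin{theorem}\label{thm:main}
Let $F$ be a Maxwell field. Let $f$ be a bounded solution, or a function with finite kinetic energy all of whose truncations $f\wedge k$ are bounded solutions. Then $f\in C([0,T];L^1(\R^6))$ and the following hold.
\begin{itemize}
\item[(i)] There is a regular Lagrangian flow $Z$ on $\{f_0>0\}$, unique up to negligible sets. Moreover $\sup_t|Z_t^\eps-Z_t|\to0$ in measure with respect to $f_0\di z$.
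\item[(ii)] For all $t$ we have $(Z_t)_\#(1_{\{f_0>0\}}\di z)=1_{\{f_t>0\}}\di z$, and $f_t\circ Z_t=f_0$ a.e.\ on $\{f_0>0\}$.
\item[(iii)] The solution $f$ is renormalized and is determined by $F$ and $f_0$. The integral $\int\beta(f_t)\di z$ is constant for every Borel $\beta\ge0$ with $\beta(0)=0$.
\end{itemize}
\end{theorem}

As in \cite{BS}, we change the quantity to be differentiated. Using a Green function we write
\[
K=(\partial_t+v\cdot\nabla_x)A+R,
\]
where $A$ has one more derivative than $F$, and $R$ has one more derivative than $J$. We then replace $P_1-P_2$ by
\[
W=P_1-P_2-A(t,X_1,P_1)+A(t,X_2,P_1).
\]
The difference $F(t,X_1)-F(t,X_2)$ disappears from $\dot W$. It is important that $A$ is evaluated twice at the \emph{same} momentum. In this way each new term contains at most two square integrable factors, which is exactly what finite energy allows.

Throughout the section $F$ is a fixed Maxwell field and $r\ge1$ is a bound on the momenta. Constants $C$ may depend on $T$, $r$, the integrability exponents and the norms of $F$ and $J$. They do not depend on the small parameters $\eps$, $\delta$, $\kappa$.

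\subsection{The Green function}

Since $|v|<1$, the operator $L_p:=\Delta_x-(v\cdot\nabla_x)^2$ is elliptic. A linear change of variables shows that its fundamental solution is
\[
\Gamma_p(x)=-\frac1{4\pi}\Big((1-|v|^2)|x|^2+(v\cdot x)^2\Big)^{-1/2}.
\]
We fix $\chi\in C_c^\infty(\{|x|<1\})$ equal to $1$ near the origin and set $G_p:=\chi\Gamma_p$. Then
\begin{equation}\label{eq:param}
L_pG_p=\delta_0-\sigma_p,
\end{equation}
where $\sigma_p(x)$ is smooth in $(x,p)$ and vanishes for $|x|\ge1$. All convolutions are in $x$.

\begin{proposition}\label{prop:green}
The following hold uniformly for $|p|\le r$, for $m\le2$ and every multi-index $\alpha$.
\begin{itemize}
\item[(a)] $|\nabla_x^m\partial_p^\alpha G_p(x)|\le C|x|^{-1-m}$ for $x\ne0$.
\item[(b)] The operator $u\mapsto\nabla_x^m(\partial_p^\alpha G_p*u)$ is bounded on $L^q(\R^3)$ for $1<q<\infty$, and it maps $L\log L$ to $L^1$ locally.
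\end{itemize}
\end{proposition}

\begin{proof}
The function $\Gamma_p(x)$ is smooth in $(x,p)$ for $x\neq0$ and is $(-1)$-homogeneous in $x$. This gives (a), and also (b) for $m\le1$, when the kernel is integrable. By \eqref{eq:param},
\[
\widehat{G_p}(\xi)=\frac{\widehat{\sigma_p}(\xi)-1}{|\xi|^2-(v\cdot\xi)^2}.
\]
The denominator is at least $|\xi|^2/(1+r^2)$. Hence $\xi_a\xi_b\,\partial_p^\alpha\widehat{G_p}$ satisfies Mikhlin's condition uniformly in $p$. The case $m=2$ follows from Calder\'on--Zygmund theory \cite{Stein}.
\end{proof}

We can now define the two parts of the force:
\begin{align*}
A(t,\cdot,p)&:=G_p*N,\qquad\text{where } N:=\curl B-v\times\curl E-(v\cdot\nabla_x)K,\\
R(t,\cdot,p)&:=\nabla G_p*(\rho-v\cdot j)+\sigma_p*K.
\end{align*}
These operations commute with mollification, so $A^\eps$ and $R^\eps$ are the functions associated with $F^\eps$. They are smooth in $(x,p)$, and $A^\eps$ is Lipschitz in time together with its derivatives in $(x,p)$, locally in $p$.

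\begin{lemma}\label{lem:split}
For a.e.\ $t$ and all $(x,p)$ we have $K^\eps=(\partial_t+v\cdot\nabla_x)A^\eps+R^\eps$.
\end{lemma}

\begin{proof}
We fix $p$, omit $\eps$ and compute in distributions. Let $\partial_\pm:=\partial_t\pm v\cdot\nabla_x$ and $\square:=\partial_t^2-\Delta_x$, so that $L_p=\partial_+\partial_--\square$. From \eqref{M} we get
\[
\partial_-K=N-j,\qquad \square E=-\nabla\rho-\partial_tj,\qquad\square B=\curl j.
\]
Since $v\times\curl j=\nabla(v\cdot j)-(v\cdot\nabla)j$, it follows that
\[
L_pK=\partial_+N-\partial_+j+\nabla\rho+\partial_tj-v\times\curl j=\partial_+N+\nabla(\rho-v\cdot j).
\]
Now use $K=G_p*L_pK+\sigma_p*K$, which is a consequence of \eqref{eq:param}.
\end{proof}

\subsection{Maximal estimates for the Lorentz force}

\begin{proposition}\label{prop:max}
For every $\eps>0$ and $\delta\in(0,1/2)$ there are Borel functions $g,h\ge0$ of $(t,x)$ such that
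\[
\|g(t)\|_{L^2}\le C\ \text{ for all }t,\qquad\|h(t)\|_{L^1}\le C|\log\delta|\ \text{ for a.e. }t,
\]
and such that, for $|p|\le r$ and all $x,x'$ (we omit the time variable),
\begin{align}
2|F^\eps(x)|+|\nabla_xA^\eps(x,p)|&\le g(x),\label{eq:g0}\\
|A^\eps(x,p)-A^\eps(x',p)|+|\nabla_pA^\eps(x,p)-\nabla_pA^\eps(x',p)|&\le|x-x'|\big(g(x)+g(x')\big),\label{eq:g1}\\
|R^\eps(x,p)-R^\eps(x',p)|&\le(|x-x'|+\delta)\big(C+h(x)+h(x')\big).\label{eq:h}
\end{align}
If $J\in L^\infty_tL^q_x$ with $1<q<\infty$, then \eqref{eq:h} also holds with $\delta=0$ and $\|h(t)\|_{L^q}\le C$.
\end{proposition}

\begin{proof}
The Sobolev embedding in the variable $p$ gives, for $1\le q<\infty$,
\begin{equation}\label{eq:sup}
\int\sup_{|p|\le r}|u(x,p)|^q\di x\le C\sum_{|\alpha|\le4}\ \sup_{|p|\le r}\int|\partial_p^\alpha u(x,p)|^q\di x.
\end{equation}
The function $N$ is a combination of first derivatives of $F$ with coefficients smooth in $p$. So \eqref{eq:sup} and Proposition~\ref{prop:green}(b) show that
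\[
a:=\sup_{|p|\le r}\big(|\nabla_xA^\eps|+|\nabla_x\nabla_pA^\eps|\big)
\]
satisfies $\|a(t)\|_{L^2}\le C\|F(t)\|_{L^2}$. By \eqref{eq:haj} and the maximal theorem we can take $g:=2|F^\eps|+CMa$.

We turn to $R^\eps$. The term $\sigma_p*K^\eps$ is Lipschitz in $x$ with constant $C\|F(t)\|_{L^2}$. For the other term let
\[
\omega_\delta(y):=\frac{1_{\{|y|\le1\}}}{|y|^2(|y|+\delta)},\qquad\|\omega_\delta\|_{L^1}=4\pi\log(1+1/\delta).
\]
We claim that, with $d:=|y-y'|$,
\[
|\nabla G_p(y)-\nabla G_p(y')|\le C(d+\delta)\big(\omega_\delta(y)+\omega_\delta(y')\big).
\]
We may assume $|y|\le|y'|$ and $|y|\le1$, and we use Proposition~\ref{prop:green}(a). If $|y|\le2(d+\delta)$, the left hand side is at most $C|y|^{-2}\le3C(d+\delta)\omega_\delta(y)$. Otherwise the mean value theorem bounds it by $Cd|y|^{-3}\le Cd\,\omega_\delta(y)$. The claim follows, and it gives \eqref{eq:h} with $h:=C\omega_\delta*|J^\eps|$.

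If $J\in L^\infty_tL^q_x$, take instead $h:=CM\big(\sup_{|p|\le r}|\nabla^2_xG_p*(\rho^\eps-v\cdot j^\eps)|\big)$ and argue as for $g$.
\end{proof}

For $z_i=(x_i,p_i)$, $i=1,2$, we write $v_i:=v(p_i)$ and introduce
\begin{equation}\label{eq:YW}
Y:=x_1-x_2,\qquad W:=p_1-p_2-A^\eps(t,x_1,p_1)+A^\eps(t,x_2,p_1).
\end{equation}
Given two vectors $e_1,e_2\in\R^3$, a dot denotes the total time derivative when
\begin{equation}\label{eq:approx}
\dot x_i=v_i,\qquad\dot p_i=K^\eps(t,z_i)+e_i.
\end{equation}
The next lemma replaces \eqref{eq:haj}.

\begin{lemma}\label{lem:key}
For a.e.\ $t$ we have $\dot Y=v_1-v_2$ and
\begin{equation}\label{eq:Wdot}
\begin{aligned}
\dot W={}&e_1-e_2+(v_1-v_2)\times B^\eps(x_2)-\big((v_1-v_2)\cdot\nabla_x\big)A^\eps(x_2,p_1)\\
&+R^\eps(x_1,p_1)-R^\eps(x_2,p_1)-\big[\nabla_pA^\eps(x_1,p_1)-\nabla_pA^\eps(x_2,p_1)\big]\dot p_1.
\end{aligned}
\end{equation}
Assume $|p_1|\le r$ and $e_2=0$. Set $\bar g:=g(x_1)+g(x_2)$ and $\bar h:=h(x_1)+h(x_2)$. Then
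\begin{align}
|\dot Y|&\le|p_1-p_2|\le|W|+\bar g|Y|,\label{eq:k1}\\
|\dot W|&\le|e_1|+\bar g|W|+(3\bar g^2+|e_1|^2)|Y|+(|Y|+\delta)(C+\bar h).\label{eq:k2}
\end{align}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:split}, for $i=1,2$,
\[
\frac{\mathrm d}{\mathrm dt}A^\eps(t,x_i,p_1)=(K^\eps-R^\eps)(x_i,p_1)+\big((v_i-v_1)\cdot\nabla_x\big)A^\eps(x_i,p_1)+\nabla_pA^\eps(x_i,p_1)\dot p_1.
\]
In $\dot W$ the two terms $K^\eps(x_1,p_1)$ cancel. The remaining force terms are
\[
K^\eps(x_2,p_1)-K^\eps(x_2,p_2)=(v_1-v_2)\times B^\eps(x_2).
\]
This proves \eqref{eq:Wdot}. Inequality \eqref{eq:k1} follows from \eqref{eq:g1}.

By \eqref{eq:g0} and \eqref{eq:k1}, the two terms of \eqref{eq:Wdot} containing $v_1-v_2$ contribute at most $\bar g|W|+\bar g^2|Y|$. The last term is at most $\bar g|Y|(\bar g+|e_1|)\le(2\bar g^2+|e_1|^2)|Y|$. Adding \eqref{eq:h} we get \eqref{eq:k2}.
\end{proof}

\subsection{Existence and uniqueness of the flow}

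We regard an integral curve of $b$ as an approximate integral curve of $b^\eps$. In this way Lemma~\ref{lem:key} is only ever applied to regularized fields.

\begin{proposition}\label{prop:conv}
Let $\eta$ be a finite measure concentrated on integral curves of $b$, such that the densities of $(\mathrm{ev}_t)_\#\eta$ are bounded uniformly in $t\in[0,T]$. Then
\[
\sup_{t\in[0,T]}|\gamma(t)-Z^\eps_t(\gamma(0))|\to0\qquad\text{in $\eta$-measure as }\eps\to0.
\]
\end{proposition}

\begin{proof}
In this proof constants may also depend on $\eta$. Write $\gamma=(X_1,P_1)$ and $Z^\eps(\gamma(0))=(X_2,P_2)$. These curves satisfy \eqref{eq:approx} with $e_2=0$ and $|e_1|\le2|F-F^\eps|(t,X_1)$.

The sets $\mathcal G_r:=\{\gamma:\sup_t|P_1|\le r-1\}$ exhaust the space of curves, so it is enough to work on one of them. Let $\tau(\gamma)$ be the first time at which $|P_1-P_2|=1$, with $\tau=T$ if there is none. On $[0,\tau]$ both momenta are bounded by $r$. Both families of curves have marginals with bounded density, the second because $Z^\eps_t$ preserves the Lebesgue measure. Therefore, for Borel $\phi\ge0$ and $i=1,2$,
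\begin{equation}\label{eq:compr}
\int_{\mathcal G_r}\int_0^\tau\phi(t,X_i)\di t\di\eta\le C\int_0^T\!\!\int_{\R^3}\phi\di x\di t.
\end{equation}

Set $\delta:=\eps+\|F-F^\eps\|_{L^2_{t,x}}$ and $\Lambda:=|\log\delta|^{1/2}$. We take $\eps$ so small that $\delta\le1/3$, whence $\Lambda\ge1$. By \eqref{eq:compr} and Proposition~\ref{prop:max}, the integrals of $\bar g^2$, $|e_1|^2$ and $\bar h$ with respect to $1_{\{t<\tau\}}\di t\di\eta$ on $\mathcal G_r$ are at most $C$, $C\delta^2$ and $C\Lambda^2$ respectively. Consider
\[
\DD(t):=\Lambda(|Y|+\delta)+|W|,\qquad\DD^*:=\sup_{[0,\tau]}\DD.
\]
The two curves start at the same point, so $\DD(0)=\Lambda\delta$. By \eqref{eq:k1} and \eqref{eq:k2},
\[
\frac{\mathrm d}{\mathrm dt}\log\DD\le\Lambda+\bar g+\frac{|e_1|}{\Lambda\delta}+\frac{3\bar g^2+|e_1|^2+C+\bar h}{\Lambda}.
\]
Integrating, and using the Cauchy--Schwarz inequality for the second and third terms, we find
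\[
\int_{\mathcal G_r}\log\frac{\DD^*}{\Lambda\delta}\di\eta\le C\Lambda.
\]
The integrand is nonnegative, and it exceeds $\Lambda^2/2$ where $\DD^*>\Lambda\sqrt\delta$. Hence this set has measure at most $C/\Lambda$. We conclude that $\DD^*\to0$ in measure on $\mathcal G_r$.

We have $|Y|\le\DD^*$ on $[0,\tau]$. To control the momenta we use \eqref{eq:k1} and \eqref{eq:g0}:
\[
\sup_{[0,\tau]}|P_1-P_2|^2\le2\int_0^\tau|P_1-P_2|\,|\dot P_1-\dot P_2|\di t\le2\DD^*\int_0^\tau(1+\bar g)(\bar g+|e_1|)\di t.
\]
The last integral is bounded in $L^1(\mathcal G_r,\eta)$, so the left hand side tends to zero in measure. In particular $\tau=T$ outside a set of vanishing measure, and the proof is complete.
\end{proof}

To pass from trajectories to densities we use time reversal, in the spirit of \cite{BC}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume first that $f$ is a bounded solution, and let $\eta$ be as in \eqref{eq:super}. By Proposition~\ref{prop:conv}, along a subsequence $Z^\eps(\gamma(0))\to\gamma$ uniformly for $\eta$-a.e.\ $\gamma$. So the limit $Z(z):=\lim Z^\eps(z)$ exists for a.e.\ $z\in\{f_0>0\}$, and $\gamma=Z(\gamma(0))$ for $\eta$-a.e.\ $\gamma$. It follows that the whole family $Z^\eps$ converges to $Z$ in measure, that almost all the curves $Z(z)$ are integral curves, and that $f_t\di z=(Z_t)_\#(f_0\di z)$. Since the maps $Z^\eps$ depend only on $F$, the solution is determined by $F$ and $f_0$.

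Let $\tilde f_{\eps,t}:=f_0\circ(Z^\eps_t)^{-1}$. Then $\tilde f_{\eps,t}\di z=(Z^\eps_t)_\#(f_0\di z)$ converges narrowly to $f_t\di z$, and $\|\tilde f_{\eps,t}\|_{L^2}=\|f_0\|_{L^2}$. Thus $\tilde f_{\eps,t}\rightharpoonup f_t$ in $L^2$ and $\|f_t\|_{L^2}\le\|f_0\|_{L^2}$.

The function $f(t-s,x,-p)$ is a bounded solution for $s\in(0,t)$, with Maxwell field $(E,-B)(t-s)$ and sources $(\rho,-j)(t-s)$. Applying to it what we have just proved gives the opposite inequality. Hence $\|f_t\|_{L^2}$ is constant. It follows that $\tilde f_{\eps,t}\to f_t$ strongly in $L^2$ and that $t\mapsto f_t$ is strongly continuous in $L^2$. All these functions are nonnegative and have the same integral, so by Scheff\'e's lemma both statements also hold in $L^1$.

Let $\beta$ be locally Lipschitz with $\beta(0)=0$, so that $|\beta(f_0)|\le Cf_0$. Passing to the limit in $\beta(\tilde f_{\eps,t})\di z=(Z_t^\eps)_\#(\beta(f_0)\di z)$ we obtain
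\begin{equation}\label{eq:push}
\beta(f_t)\di z=(Z_t)_\#(\beta(f_0)\di z).
\end{equation}
For $\varphi\in C_c^\infty((0,T)\times\R^6)$, integrate the identity $\int_0^T\frac{\mathrm d}{\mathrm dt}\varphi(t,Z_t(z))\di t=0$ against $\beta(f_0)\di z$. By \eqref{eq:push} this shows that $\beta(f)$ solves \eqref{V}. Constants also solve \eqref{V}, so $f$ is renormalized.

Taking $\beta(s)=ks\wedge1$ in \eqref{eq:push} and letting $k\to\infty$ gives the first part of (ii). In particular $Z$ is a regular Lagrangian flow. Taking $\beta(s)=s,s^2,s^3$ gives
\[
\int(f_t\circ Z_t-f_0)^2f_0\di z=\int f_t^3\di z-2\int f_t^3\di z+\int f_t^3\di z=0.
\]
This completes (ii), which implies the conservation of $\int\beta(f_t)$. If $Z'$ is another regular Lagrangian flow on $\{f_0>0\}$, Proposition~\ref{prop:conv} applies to $Z'_\#(f_0\di z)$ and shows that $Z^\eps\to Z'$. Hence $Z'=Z$ a.e.

In the general case we apply the above to $u^k:=f\wedge k\in C([0,T];L^1)$. By continuity $u^k_t=u^{k+1}_t\wedge k$ for all $t$, and we choose the representative $f_t:=\sup_ku^k_t$. Conservation of mass gives $\|f_t-u^k_t\|_{L^1}=\|f_0-u_0^k\|_{L^1}\to0$, so $f\in C([0,T];L^1)$. The measures $u_0^k\di z$ and $f_0\di z$ are finite and mutually absolutely continuous, so the flow $Z$ is the same for all $k$. All the assertions follow by letting $k\to\infty$.
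\end{proof}

\subsection{A Lusin-type regularity result}

When the sources are in $L^q$ with $q>1$ there is no logarithmic loss, and we recover the kind of regularity known for Sobolev vector fields.

\begin{theorem}\label{thm:lusin}
In the setting of Theorem~\ref{thm:main}, assume that $J\in L^\infty_tL^q_x$ with $1<q<\infty$. Let $O_r:=\{z:f_0(z)>0,\ \sup_s|Z_s(z)|<r\}$. For every $t\in[0,T]$ and $\lambda>0$ there is a Borel set $\Sigma\subset O_r$ such that
\[
|O_r\setminus\Sigma|\le\frac C\lambda,\qquad|Z_t(z)-Z_t(z')|\le e^\lambda|z-z'|\quad\text{for all }z,z'\in\Sigma.
\]
\end{theorem}

\begin{proof}
Let $U_\eps:=\{z:\sup_s|Z^\eps_s(z)|\le r\}$. We apply Lemma~\ref{lem:key}, with $e_1=e_2=0$ and $\delta=0$, to the trajectories of $b^\eps$ starting from $z,z'\in U_\eps$. The function $\DD:=|Y|+|W|$ satisfies
\[
\dot\DD\le C(1+\bar g^2+\bar h)\DD,\qquad(1+\bar g)^{-1}|z_1-z_2|\le\DD\le(2+\bar g)|z_1-z_2|.
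\]
By Gronwall's lemma, $|Z^\eps_t(z)-Z^\eps_t(z')|\le e^{\Phi(z)+\Phi(z')}|z-z'|$, where
\[
\Phi(z):=C+g(0,X_0^\eps(z))+g(t,X^\eps_t(z))+C\int_0^t(g^2+h)(s,X_s^\eps(z))\di s.
\]
The flow preserves the Lebesgue measure and maps $U_\eps$ into $\{|z|\le r\}$. Hence $\int_{U_\eps}\Phi\di z\le C$. So the set $\Sigma_\eps:=U_\eps\cap\{\Phi\le\lambda/2\}$ satisfies $|U_\eps\setminus\Sigma_\eps|\le C/\lambda$.

By Kirszbraun's theorem, $Z^\eps_t|_{\Sigma_\eps}$ extends to an $e^\lambda$-Lipschitz map $\Psi_\eps:\R^6\to\{|z|\le r\}$. Choose a sequence $\eps\to0$ along which $\Psi_\eps\to\Psi$ locally uniformly and $\sup_s|Z_s^\eps-Z_s|\to0$ a.e.\ on $O_r$. Let $\Sigma$ be the set of those points of convergence in $O_r$ which belong to infinitely many $\Sigma_\eps$. On $\Sigma$ we have $Z_t=\Psi$. Almost every other point of $O_r$ eventually belongs to $U_\eps\setminus\Sigma_\eps$, so Fatou's lemma gives the bound on $|O_r\setminus\Sigma|$.
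\end{proof}

\subsection{Renormalization with a source term}

We conclude the section with a local result, which requires neither a sign nor finite kinetic energy. This is the form of renormalization relevant to equations with collisions. The proof is a commutator argument as in \cite{DLode}, with the mollifier written in the variables $(Y,W)$.

\begin{theorem}\label{thm:source}
Let $F$ be a Maxwell field whose sources are functions with $|J|\log(2+|J|)\in L^1_{\rm loc}$. Let $f\in L^\infty_{\rm loc}$ and $S\in L^1_{\rm loc}$ satisfy $\partial_tf+\dive(bf)=S$ in an open subset of $(0,T)\times\R^6$. Then in the same set
\[
\partial_t\beta(f)+\dive(b\,\beta(f))=\beta'(f)S\qquad\text{for every }\beta\in C^1(\R).
\]
\end{theorem}

\begin{proof}
Multiplying $f$ by a cutoff, we may assume that $f$ and $S$ have compact support. We may also assume that $\beta$ and $\beta'$ are bounded. By Proposition~\ref{prop:green}(b), $\nabla_xA$ and $\nabla_x\nabla_pA$ are in $L^2_{\rm loc}(\di t\di z)$, and $\nabla_xR$ is in $L^1_{\rm loc}(\di t\di z)$. Their mollifications converge in the same spaces.

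For $\kappa>0$ choose $\eps=\eps(\kappa)\le\kappa$ with $\|F-F^\eps\|_{L^2_{t,x}}\le\kappa^2$, and define $Y,W$ by \eqref{eq:YW}. For an integrable function $\Xi(t,z_1,y,w)$ set
\[
\TT_\kappa\Xi(t,z_2):=\kappa^{-6}\int\Xi\Big(t,z_1,\frac Y\kappa,\frac W\kappa\Big)\di z_1,\qquad\TT_0\Xi(t,z):=\int\Xi(t,z,y,w)\di y\di w.
\]

\textbf{Claim:} if $\Xi_\kappa\to\Xi$ in $L^1$ as $\kappa\to0$, then $\TT_\kappa\Xi_\kappa\to\TT_0\Xi$ in $L^1$.

For fixed $(t,z_1)$ the map $z_2\mapsto(Y,W)$ is a measure preserving bijection of $\R^6$. So $\TT_\kappa$ preserves integrals and is an $L^1$ contraction. It is therefore enough to treat $\Xi_\kappa=\Xi\ge0$ continuous with compact support. Substituting $z_1=z_2+\kappa(y,w')$ gives
\[
\TT_\kappa\Xi(t,z_2)=\int\Xi(t,z_1,y,w'-a_\kappa)\di y\di w',\qquad a_\kappa:=\frac{A^\eps(t,x_1,p_1)-A^\eps(t,x_2,p_1)}\kappa.
\]
By continuity of translations, $a_\kappa\to(y\cdot\nabla_x)A(t,z_2)$ in $L^2_{\rm loc}$ of the variables $(t,z_2,y,w')$. Every sequence $\kappa\to0$ has a subsequence along which this convergence holds a.e., and then $\liminf\TT_\kappa\Xi\ge\TT_0\Xi$ a.e.\ by Fatou's lemma. Both sides have the same integral, so the convergence holds in $L^1$. This proves the claim.

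\smallskip

Fix $\varphi(y,w)\in C_c^\infty(\R^6)$ with integral $1$. The function $f_\kappa:=\TT_\kappa(f\varphi)$ is smooth in $z$ and converges to $f$ in $L^1$. Testing the equation of $f$ with $\varphi(Y/\kappa,W/\kappa)$ we get
\begin{equation}\label{eq:comm}
\partial_tf_\kappa+b\cdot\nabla f_\kappa=\TT_\kappa\big(S\varphi+f\,\nabla\varphi\cdot V_\kappa\big).
\end{equation}
Here $V_\kappa:=\kappa^{-1}(\dot Y,\dot W)$ is computed with $e_i=(K-K^\eps)(t,z_i)$. It is regarded as a function of $(t,z_1,y,w)$ through the relations $x_2=x_1-\kappa y$ and $p_2=p_1-\kappa(w+a_\kappa)$.

In these variables $a_\kappa\to(y\cdot\nabla_x)A(t,z_1)$ in $L^2_{\rm loc}$. As $v$ is smooth and Lipschitz, it follows that
\[
\frac{v_1-v_2}\kappa\to\nu:=\nabla v(p_1)\big(w+(y\cdot\nabla_x)A\big)\qquad\text{in }L^2_{\rm loc}.
\]
Moreover $(e_1-e_2)/\kappa\to0$ in $L^2_{\rm loc}$ by the choice of $\eps$. After division by $\kappa$, each remaining term of \eqref{eq:Wdot} is either a product of two factors converging in $L^2_{\rm loc}$ or a difference quotient of $R^\eps$. Hence $V_\kappa\to V$ in $L^1_{\rm loc}$, where
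\[
V:=\Big(\nu,\ \nu\times B-(\nu\cdot\nabla_x)A+(y\cdot\nabla_x)R-\big[(y\cdot\nabla_x)\nabla_pA\big]K\Big)
\]
and all coefficients are evaluated at $(t,z_1)$.

The field $V$ is linear in $(y,w)$. The symmetry of $\nabla v$ gives $\dive_w(\nu\times B)=0$. Therefore
\[
\dive_{y,w}V=\sum_{a,c}\partial_{p_c}v_a\,\partial_{x_a}A_c-\sum_{a,c}\partial_{p_c}v_a\,\partial_{x_a}A_c=0,
\]
and so $\int\nabla\varphi\cdot V\di y\di w=0$. By the claim, the right hand side of \eqref{eq:comm} converges to $S$ in $L^1$. We multiply \eqref{eq:comm} by $\beta'(f_\kappa)$, use the chain rule and let $\kappa\to0$.
\end{proof}

\section{The coupled system}\label{sec:nonlinear}

We say that $(f,F)$ is a \emph{bounded} (respectively \emph{renormalized}) \emph{finite energy solution} of \eqref{V}--\eqref{S} on $[0,T]$ if $F$ is a Maxwell field with sources \eqref{S} and $f$ is a bounded (respectively renormalized) solution of \eqref{V}. No condition is imposed on how the solution was constructed.

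\subsection{Lagrangian structure of weak solutions}

\begin{theorem}\label{thm:rvm}
Every bounded or renormalized finite energy solution of the relativistic Vlasov--Maxwell system satisfies the conclusions of Theorem~\ref{thm:main}. In particular, every bounded finite energy solution is renormalized and is transported by its unique regular Lagrangian flow. It belongs to $C([0,T];L^m(\R^6))$ for $1\le m<\infty$ and conserves all its Casimir integrals. Its flow satisfies the estimate of Theorem~\ref{thm:lusin}.
\end{theorem}

\begin{proof}
The first statement is a particular case of Theorem~\ref{thm:main}. If $f$ is bounded, continuity in $L^m$ follows from continuity in $L^1$. Moreover $J\in L^\infty_tL^{4/3}_x$ by \eqref{eq:interp}, so Theorem~\ref{thm:lusin} applies.
\end{proof}

\subsection{Compactness and existence for integrable data}

The next proof relies on the fact that Theorem~\ref{thm:main} allows measures as sources, since at first nothing more is known about the limit.

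\begin{theorem}\label{thm:compact}
Let $(f^n,F^n)$ be bounded or renormalized finite energy solutions on $[0,T]$, with energies bounded uniformly in $n$ and $t$. Assume that $f^n_0\to f_0$ in $L^1(\R^6)$. Then there is a renormalized finite energy solution $(f,F)$ such that, along a subsequence and for every $t\in[0,T]$,
\[
f^n_t\to f_t\ \text{ strongly in }L^1(\R^6),\qquad F^n_t\rightharpoonup F_t\ \text{ weakly in }L^2(\R^3).
\]
\end{theorem}

\begin{proof}
The sources $J^n$ are bounded in $L^\infty_tL^1_x$. By \eqref{M}, the maps $t\mapsto F^n_t$ are equicontinuous in the sense of distributions. So along a subsequence $F^n_t\rightharpoonup F_t$ for all $t$, and $F$ is a Maxwell field whose sources are the weak$^*$ limit of $J^n$.

By Theorem~\ref{thm:main}, $f^n\wedge k$ is a bounded solution for the field $F^n$. It is bounded in $L^\infty_tL^2_z$ and equicontinuous in time in the sense of distributions. After a diagonal extraction, $f^n_t\wedge k\rightharpoonup u^k_t$ in $L^2$ for all $t$ and all $k\in\mathbb N$. Theorem~\ref{thm:av} allows us to pass to the limit in the force term against test functions of the form $\varphi_1(t,x)\varphi_2(p)$, and hence against all test functions. Thus $u^k$ is a bounded solution for the field $F$, with $u_0^k=f_0\wedge k$.

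We apply Theorem~\ref{thm:main} to both $u^k$ and $f^n\wedge k$. For $m=1,2$ it gives
\[
\|u^k_t\|_{L^m}=\|f_0\wedge k\|_{L^m}=\lim_n\|f^n_0\wedge k\|_{L^m}=\lim_n\|f^n_t\wedge k\|_{L^m}.
\]
Hence $f^n_t\wedge k\to u^k_t$ strongly in $L^2$, and then in $L^1$. Moreover
\[
\|f^n_t-f^n_t\wedge k\|_{L^1}=\|(f^n_0-k)_+\|_{L^1},
\]
which tends to zero as $k\to\infty$, uniformly in $n$. Therefore $f^n_t$ converges in $L^1$ to some $f_t$ with $f_t\wedge k=u^k_t$.

By Fatou's lemma $f$ has finite kinetic energy, so it is renormalized by Theorem~\ref{thm:main}. The $L^1$ convergence shows that the sources of $F$ are given by \eqref{S}.
\end{proof}

\begin{theorem}\label{thm:existence}
Let $0\le f_0\in L^1(\R^6)$ and $F_0=(E_0,B_0)$ have finite energy, with $\dive E_0=\int f_0\di p$ and $\dive B_0=0$. Then \eqref{V}--\eqref{S} has a global renormalized solution with these data. It satisfies $\mathcal E(f_t,F_t)\le\mathcal E(f_0,F_0)$, and the conclusions of Theorem~\ref{thm:main} hold on every interval $[0,T]$.
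\end{theorem}

\begin{proof}
Let $\rho_0:=\int f_0\di p$, $f_0^n:=f_0\wedge n$ and $\mu_n:=\int(f_0-f^n_0)\di p$. For a nonnegative $\mu\in L^1(\R^3)$ we have
\[
\|\nabla\Delta^{-1}\mu\|_{L^2}^2=\frac1{4\pi}\iint\frac{\mu(x)\mu(y)}{|x-y|}\di x\di y.
\]
This quantity is finite for $\mu=\rho_0$, because $\nabla\Delta^{-1}\rho_0$ is the orthogonal projection of $E_0$ onto gradients. Since $0\le\mu_n\le\rho_0$ and $\mu_n\to0$ a.e., dominated convergence gives $\nabla\Delta^{-1}\mu_n\to0$ in $L^2$.

The data $f^n_0$ and $F_0^n:=(E_0-\nabla\Delta^{-1}\mu_n,B_0)$ satisfy the assumptions of Theorem~\ref{thm:DL}, and their energies converge to $\mathcal E(f_0,F_0)$. We apply Theorem~\ref{thm:compact} to the corresponding solutions on $[0,T]$ for every integer $T$, and take a diagonal subsequence. The energy inequality passes to the limit by lower semicontinuity.
\end{proof}

\end{document}
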